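# Stable, simple and rosy division rings are finite-dimensional over their centres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every division ring with a stable, simple or rosy theory is finite-dimensional over its centre. This was known in positive characteristic, and in characteristic zero under additional hypotheses on rank, weight or burden. It follows that every stable ring satisfies a polynomial identity, that strongly stable division rings are commutative, and that the stable fields conjecture implies the commutativity of all stable division rings. We also prove commutativity when the centre has no proper definable subfield.

## 1. Introduction

A division ring is *centrally finite* if it has finite dimension over its centre. It is an old question whether every stable division ring is commutative. As Milliet explains in [M1], the question has two parts: to show that the ring is centrally finite, and to show that its centre has trivial Brauer group. This paper settles the first part.

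### Previous results

- Superstable division rings are commutative (Cherlin [Ch], Cherlin–Shelah [CS]). So are supersimple ones (Pillay–Scanlon–Wagner [PSW]).
- Superrosy division rings and division rings of finite burden are centrally finite. A division ring with a simple theory and a generic of weight one is commutative. These results are due to Hempel and Palacín [HP].
- In **positive characteristic**, a division ring is centrally finite if its theory is stable or simple (Milliet [M1]), rosy [HP], or NTP₂ (Milliet [M2]).
- The stable fields conjecture says that infinite stable fields are separably closed. Conant, Freitag, Terry and Ye [CFTY] recently proved it in positive characteristic. Together with [M1], this shows that stable division rings of positive characteristic are commutative.

In characteristic zero, central finiteness has, to my knowledge, remained open even for stable division rings.

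### New results

**Theorem A.** *Let $T$ be a complete theory. Suppose that $T$ is rosy, or that $T$ has neither TP₂ nor the strict order property. Then every division ring interpretable in a model of $T$ is centrally finite.*

Stable and simple theories satisfy both alternatives. There is no assumption on the characteristic or on any rank. In the rosy case the conclusion cannot be strengthened to commutativity, since Hamilton's quaternions are interpretable in the real field.

**Corollary B.**

1. *The stable fields conjecture implies that every stable division ring is commutative.*
2. *Every strongly stable division ring is commutative.*
3. *Every stable associative unital ring satisfies a polynomial identity.*

We also settle a case of the second part of the question.

**Theorem C.** *A stable field of characteristic zero with no proper definable subfield has trivial Brauer group. Hence a stable division ring whose centre is such a field is commutative.*

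We do not prove commutativity for all stable division rings of characteristic zero. Nor do we decide whether NIP division rings of characteristic zero are centrally finite.

### Method and credit

The starting point is Johnson's "bottom-up" construction of Artin–Schreier hypercubes [J]. The earlier "top-down" argument of Kaplan, Scanlon and Wagner [KSW] starts with many multiplicative translates of an additive subgroup and analyses their intersection. Johnson first prescribes a set of roots and forms the polynomial vanishing on it. He then factors this polynomial in $n$ ways, omitting one generator at a time. The factorisations produce explicit elements of the intersections.

We use this idea twice.

In Section 3 we transfer Johnson's construction to linear differential operators and show that certain derivations are surjective. For inner derivations this step is essentially due to Milliet [M2], who follows the top-down route.

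In Section 4 we prescribe the poles of a rational function and show that there are many logarithmic derivatives. This is the main new step. The use of the logarithmic derivative on the centre of a centraliser comes from Hempel and Palacín [HP], as does the aim of conjugating an element to its negative. Their proofs of both steps use the Lascar inequalities. Our arguments use no rank.

## 2. Two chain conditions

Having dimension at most $n$ over the centre is a first-order property. We may therefore work in a monster model of $T^{\mathrm{eq}}$. "Definable" means definable with parameters.

A *family* is a set of subgroups of a definable abelian group $G$, all defined by instances of one formula. Call subgroups $H_1,\dots,H_n$ *independent* if
$$\Big[\bigcap_{j\ne i}H_j:\bigcap_j H_j\Big]=\infty\qquad\text{for every } i.$$
For subgroups $A'\subseteq A$ and $H$ we have
$$[A:A\cap H]\ \ge\ [A':A'\cap H]. \tag{1}$$
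In particular, a subtuple of an independent tuple is independent.

Theorem A needs only the following two properties of $T$.

> **(C1)** No family contains an infinite strictly increasing or strictly decreasing chain.
>
> **(C2)** In each family, the lengths of independent tuples are bounded.

The next lemma is standard; compare [CKS], [EKP] and [HP, §3]. We include a proof.

**Lemma 2.1.** *A theory without the strict order property satisfies (C1). An NTP₂ theory satisfies (C2). A rosy theory satisfies both.*

*Proof.* The first statement is immediate from the definition of the strict order property.

Suppose $H_1,\dots,H_n$ are independent. For each $i$, choose elements $g_{i,m}\in\bigcap_{j\neq i}H_j$, for $m<\omega$, in distinct cosets of $H_i$. For fixed $i$, the cosets $g_{i,m}+H_i$ are pairwise disjoint. For any $m_1,\dots,m_n$, the element $\sum_i g_{i,m_i}$ lies in every coset $g_{i,m_i}+H_i$. If $n$ is unbounded within one family, compactness gives TP₂.

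Now let $T$ be rosy. We use three standard properties of thorn-independence [A]:

- Local character: there is a regular cardinal $\kappa$ such that every finite tuple is independent from any set $B$ over some subset of $B$ of size less than $\kappa$.
- Base monotonicity.
- If $g$ is independent from $c$ over $B$ and $c\in\operatorname{dcl}(Bg)$, then $c\in\operatorname{acl}(B)$.

Suppose (C1) or (C2) fails for some family. Then for all $n$ and $d$ the family has members $H_1,\dots,H_n$ such that every step of
$$G\supseteq H_1\supseteq H_1\cap H_2\supseteq\dots\supseteq H_1\cap\dots\cap H_n$$
has index at least $d$. For (C2) this follows from (1). For (C1), take widely spaced terms of a chain.

By (1) and compactness, there are definable subgroups $(H_i)_{i<\kappa}$ such that, whenever $i_1<\dots<i_r$, the group $H_{i_1}\cap\dots\cap H_{i_r}$ has infinite index in $H_{i_1}\cap\dots\cap H_{i_{r-1}}$. Let $A$ be a small set over which these groups and $G$ are defined.

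We claim that there is $g\in G$ whose cosets $c_i=g+H_i$, viewed as imaginaries, satisfy $c_i\notin\operatorname{acl}(Ac_{<i})$ for all $i$. These conditions form a partial type in $g$. A finite part of it involves only finitely many indices $i_1<\dots<i_r$. To satisfy that part, adjust $g$ successively, at stage $s$ by an element of $H_{i_1}\cap\dots\cap H_{i_{s-1}}$. Such an adjustment fixes the earlier cosets and lets $c_{i_s}$ range over an infinite definable set. So we can arrange that $c_{i_s}\notin\operatorname{acl}(Ac_{i_1}\dots c_{i_{s-1}})$. This proves the claim.

By local character and base monotonicity, $g$ is independent from $c_i$ over $Ac_{<i}$ for some $i<\kappa$. Since $c_i\in\operatorname{dcl}(Ag)$, we get $c_i\in\operatorname{acl}(Ac_{<i})$, a contradiction. ∎

**Lemma 2.2.** *Assume (C1) and (C2). Let $H_0,H_1,\dots$ belong to a family of subgroups of $G$. Suppose that for each $m$, the groups $H_0,\dots,H_m$ are subspaces for some vector space structure on $G$ over an infinite division ring. Then $\bigcap_{j<\omega}H_j=H_0\cap\dots\cap H_r$ for some $r$.*

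*Proof.* By (C2), choose $n$ such that no tuple of length greater than $n$ from the family is independent. By hypothesis, each index between two nested finite intersections of the $H_j$ is $1$ or infinite. So from a finite intersection of more than $n$ of the $H_j$, one term can be omitted without changing the intersection.

Thus every $H_0\cap\dots\cap H_m$ is an intersection of at most $n$ members of the family. These intersections form a family, and (C1) applies. ∎

## 3. A bottom-up hypercube for derivations

Let $D$ be a division ring with a derivation $\delta$, that is, an additive map satisfying $\delta(uv)=\delta(u)v+u\delta(v)$. Its kernel $C$ is a division subring. All dimensions over $C$, including $[D:C]$, are right dimensions.

Let $R=D[\partial]$ be the ring of differential polynomials, with the rule $\partial u=u\partial+\delta(u)$. Then $D$ is a left $R$-module on which $\partial$ acts as $\delta$. Every element of $R$ acts right $C$-linearly. For $b\in D^\times$, the element $b\partial b^{-1}\in R$ is monic of degree one. On $D$ it has kernel $bC$ and image $b\,\delta(D)$.

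The following classical lemma supplies the analogue of Johnson's additive polynomials.

**Lemma 3.1.** *For each finite-dimensional right $C$-subspace $V\subseteq D$ there is a unique monic $L_V\in R$ such that $RL_V$ is the annihilator of $V$. It has degree $\dim V$, and its kernel on $D$ is $V$. If $V=W\oplus vC$ with $v\ne0$, then*
$$L_V=(b\partial b^{-1})L_W,\qquad\text{where } b=L_W(v).$$

*Proof.* A left ideal has at most one monic generator, which gives uniqueness.

For existence, put $L_0=1$ and use induction on the dimension. Given $V=W\oplus vC$, we have $b=L_W(v)\neq0$. Put $L=(b\partial b^{-1})L_W$, which is monic of degree $\dim V$. Then $L(y)=0$ if and only if $L_W(y)\in bC$, that is, if and only if $y\in W+vC=V$.

Suppose $P\in R$ annihilates $V$. By induction $P=QL_W$ for some $Q$, and $Q(b)=P(v)=0$. Division with remainder gives $Q=Q'(b\partial b^{-1})+r$ with $r\in D$. Evaluating at $b$ gives $rb=0$. So $r=0$ and $P=Q'L$. ∎

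In particular, the kernel of a nonzero operator of degree $m$ has dimension at most $m$.

**Proposition 3.2.** *Suppose that $[D:C]$ is infinite and that $\delta$ is not surjective. Then for every $n$ there are $b_1,\dots,b_n\in D^\times$ such that*
$$\bigcap_{j\neq i}b_j\,\delta(D)\ \not\subseteq\ b_i\,\delta(D)\qquad\text{for every } i.$$

*Proof.* Choose $v_1,\dots,v_n\in D$ right linearly independent over $C$. Let $V$ be their span, and let $W_j$ be the span of all of them except $v_j$. Put $b_j=L_{W_j}(v_j)$. Lemma 3.1 gives $n$ factorisations of one operator:
$$L_V=(b_j\partial b_j^{-1})L_{W_j}\qquad(j=1,\dots,n). \tag{2}$$

Fix $z\in D\setminus\delta(D)$. Where Johnson adjoins an Artin–Schreier root, we adjoin a formal antiderivative of $z$. Let $E=D\oplus D\alpha$ be the left $D$-vector space with basis $1,\alpha$, and define
$$\partial(y+w\alpha)=\big(\delta(y)+wz\big)+\delta(w)\alpha .$$
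Then $\partial(ue)=u\,\partial(e)+\delta(u)e$ for $u\in D$ and $e\in E$, so $E$ is a left $R$-module. The map $\pi:E\to D$ given by $\pi(y+w\alpha)=w$ is $R$-linear. Its kernel is the submodule $D$.

Fix $i$, and put
$$g=L_V(v_i\alpha),\qquad e_j=L_{W_j}(v_i\alpha).$$
Since $\pi(g)=L_V(v_i)=0$, we have $g\in D$. By (2), $g=b_j\,\partial(b_j^{-1}e_j)$ for every $j$.

If $j\neq i$, then $\pi(e_j)=L_{W_j}(v_i)=0$. So $e_j\in D$, and $g\in b_j\,\delta(D)$.

On the other hand $\pi(e_i)=b_i$, so $b_i^{-1}e_i=y+\alpha$ for some $y\in D$. Hence $g=b_i(\delta(y)+z)\notin b_i\,\delta(D)$. ∎

**Corollary 3.3.** *Assume (C2). If $D$ and $\delta$ are definable, and both $C$ and $[D:C]$ are infinite, then $\delta$ is surjective.*

*Proof.* The groups $b\,\delta(D)$, for $b\in D^\times$, form a family of right $C$-subspaces of $D$. Since $C$ is infinite, a proper inclusion of subspaces has infinite index. If $\delta$ were not surjective, Proposition 3.2 would therefore give independent tuples of every length. ∎

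## 4. Logarithmic derivatives

**Proposition 4.1.** *Assume (C1) and (C2). Let $(F,\delta)$ be a definable differential field of characteristic zero, and let $x\in F$ satisfy $\delta(x)=1$. Then every element of $\mathbb Q[x]$ has the form $\delta(y)/y$ with $y\in F^\times$.*

*Proof.* The map $y\mapsto\delta(y)/y$ is a homomorphism from $F^\times$ to $(F,+)$. Its image $H$ is a definable additive subgroup, and the groups $uH$, for $u\in F^\times$, form a family.

For an integer $m\ge1$, apply (C1) to the chain $H\supseteq mH\supseteq m^2H\supseteq\cdots$. We get $m^kH=m^{k+1}H$ for some $k$, and hence $H=mH$. So $H$ is a $\mathbb Q$-subspace of $F$.

Lemma 2.2, applied to the subspaces $x^{-j}H$, now gives an $r$ such that
$$\bigcap_{j=0}^{r}x^{-j}H=\bigcap_{j=0}^{\infty}x^{-j}H. \tag{3}$$

We construct an element of the left side by prescribing its poles. Put
$$f(X)=\prod_{i=0}^r(X-i),\qquad f_i(X)=\frac{f(X)}{X-i}\quad(0\le i\le r).$$
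Each $x-i$ has derivative $1$, so it is nonzero, and
$$\frac{f_i(x)}{f(x)}=\frac{\delta(x-i)}{x-i}\in H .$$
By Lagrange interpolation, $f_0,\dots,f_r$ span the rational polynomials of degree at most $r$. Hence $x^j/f(x)\in H$ for $0\le j\le r$.

This says that $1/f(x)$ lies in the left side of (3). It therefore lies in the right side, so $P(x)/f(x)\in H$ for every $P\in\mathbb Q[X]$. Taking $P=Qf$ shows that $Q(x)\in H$ for every $Q\in\mathbb Q[X]$. ∎

## 5. Proof of Theorem A

By Lemma 2.1, we may assume (C1) and (C2) throughout this section. Let $D$ be a definable division ring.

For $a\in D$, let $\delta_a(y)=ay-ya$. This is a derivation whose kernel is the centraliser $C(a)$. The groups $C(a)$, for $a\in D$, form a family. In characteristic $p$ we have
$$\delta_a^{\,p^k}=\delta_{a^{p^k}}, \tag{4}$$
because left and right multiplication by $a$ commute. Write $a\sim b$ if $a$ and $b$ are conjugate under $D^\times$.

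**Lemma 5.1.** *Suppose $D$ has characteristic zero and $ax-xa=1$. Then $a\sim a+qx$ for every $q\in\mathbb Q$.*

*Proof.* Write $\delta=\delta_a$, so that $\delta(x)=1$. If $y\in C(x)$, applying $\delta$ to $xy=yx$ gives $y+x\delta(y)=\delta(y)x+y$. So $\delta$ maps $C(x)$ into itself.

Let $F$ be the centre of $C(x)$. It is a definable field containing $x$. For $z\in F$ and $y\in C(x)$, applying $\delta$ to $zy=yz$ gives
$$\delta(z)y+z\delta(y)=\delta(y)z+y\delta(z).$$
Since $z$ commutes with $\delta(y)\in C(x)$, it follows that $\delta(z)$ commutes with $y$. Thus $\delta(F)\subseteq F$.

By Proposition 4.1 there is $y\in F^\times$ with $y^{-1}\delta(y)=qx$. Then
$$y^{-1}ay=a+y^{-1}(ay-ya)=a+qx. \qquad ∎$$

**Lemma 5.2.** *Suppose $D$ has characteristic zero and $ax-xa=1$. Then $a\sim-a$.*

*Proof.* Each of the three pairs $(u,v)=(a,x)$, $(x,-a)$, $(-a,-x)$ satisfies $uv-vu=1$. Lemma 5.1, applied to these pairs in turn, gives
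$$a\sim a+x,\qquad x\sim x\pm a,\qquad -a\sim -a+x.$$
Therefore $a\sim a+x\sim x\sim x-a\sim-a$. ∎

**Proposition 5.3.** *For every $a\in D$, the dimension $[D:C(a)]$ is finite.*

*Proof.* Suppose that $[D:C(a)]$ is infinite. In particular $a\neq0$.

We first check that $C(a)$ is infinite. If it had finite size $q$, then $q$ would be a power of the characteristic, and $a^q=a$. By (4), the operator $\partial^q-\partial$ associated with $\delta_a$ would annihilate $D$. Lemma 3.1 would then give $[D:C(a)]\le q$.

So Corollary 3.3 applies, and $\delta_a$ is surjective.

*Characteristic $p>0$.* Since $\delta_a$ is surjective and has nonzero kernel, the kernels of its powers increase strictly. By (4),
$$C(a)\subsetneq C(a^p)\subsetneq C(a^{p^2})\subsetneq\cdots,$$
contradicting (C1). This argument is Milliet's.

*Characteristic zero.* Choose $x$ with $\delta_a(x)=1$. By Lemma 5.2 there is $y\in D^\times$ with $ay=-ya$. Then $y\in C(a^2)\setminus C(a)$.

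Every $z\in C(a^2)$ can be written as
$$z=\tfrac12(z+aza^{-1})+\tfrac12(z-aza^{-1}).$$
The first summand commutes with $a$. The second anticommutes with $a$, so it lies in $yC(a)$. Hence $C(a^2)=C(a)\oplus yC(a)$ has dimension two over $C(a)$.

It follows that $[D:C(a^2)]$ is again infinite, and we can repeat the whole argument with $a^2$ in place of $a$. This gives
$$C(a)\subsetneq C(a^2)\subsetneq C(a^4)\subsetneq\cdots,$$
contradicting (C1). ∎

*Proof of Theorem A.* We may assume that $D$ is infinite. Put $D_0=D$. If $D_i$ is not commutative, choose $a_i\in D_i$ outside the centre of $D_i$, and put
$$D_{i+1}=D_i\cap C(a_i)\subsetneq D_i.$$
Proposition 5.3, applied to the definable division ring $D_i$, shows that $[D_i:D_{i+1}]$ is finite. So every $[D:D_i]$ is finite, and every $D_i$ is infinite.

The groups $C(a_0),\dots,C(a_m)$ are right subspaces of $D$ over the infinite division ring $D_{m+1}$. By Lemma 2.2, the construction cannot continue forever. So some $F=D_m$ is commutative, and $n=[D:F]$ is finite.

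Left multiplication embeds $D$ in $\operatorname{End}(D_F)\cong M_n(F)$. Hence $D$ satisfies a polynomial identity. By Kaplansky's theorem, a division ring satisfying a polynomial identity is centrally finite. (Alternatively, apply [L, Theorem 15.8].) ∎

## 6. Consequences

*Proof of Corollary B.* Finite fields and separably closed fields have trivial Brauer group. By Theorem A, a stable division ring whose centre is finite or separably closed is therefore commutative. The centre is a definable field, so this proves the first statement.

Johnson and Ye [JY] proved that every infinite field definable in a strongly stable theory is algebraically closed. This gives the second statement.

For the third, let $A$ be a stable ring with Jacobson radical $J$. By Baldwin and Rose [BR], $J^m=0$ for some $m$, and $A/J$ is a finite product of matrix rings over division rings. The ideal $J$ is definable, and each of these division rings has the form $e(A/J)e$ for an idempotent $e$. So they are interpretable in $A$, and they are centrally finite by Theorem A.

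Hence $A/J$ embeds in an $n\times n$ matrix ring over a commutative ring, for some $n$. By the Amitsur–Levitzki theorem it satisfies the standard identity $s_{2n}=0$. Then $A$ satisfies $(s_{2n})^m=0$. ∎

Sections 3 and 4 also give a result on differential fields.

**Corollary 6.1.** *Let $(K,\delta)$ be a differential field of characteristic zero with $\delta\ne0$, definable in a theory as in Theorem A. Then $\delta:K\to K$ is surjective, and so is the logarithmic derivative $K^\times\to K$.*

*Proof.* The field of constants contains $\mathbb Q$, and a nonconstant element is transcendental over it. So $\delta$ is surjective by Corollary 3.3.

Given $u\in K^\times$, choose $x$ with $\delta(x)=u$. Proposition 4.1, applied to the derivation $u^{-1}\delta$ and the element $1\in\mathbb Q[x]$, gives $y\in K^\times$ with $\delta(y)/y=u$. ∎

## 7. Proof of Theorem C

In this section $T$ is stable. The hypothesis and the conclusion of Theorem C are both expressed by first-order schemes, so we continue to work in the monster model. We use three standard facts.

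- **(S1)** For each formula $\varphi$, complete $\varphi$-types are definable, and the compact space of these types has finite Cantor–Bendixson rank [Pi, Chapter 1].
- **(S2)** Any intersection of members of a family is a finite subintersection. This is the Baldwin–Saxl condition [Po, Proposition 1.4].
- **(S3)** The additive and multiplicative groups of an infinite definable field $K$ are connected and have the same generic type [Po, Theorem 5.10].

By (S3), the complement of a proper definable subgroup $H$ of $K^\times$ is additively generic. Equivalently, some finitely many additive translates of $H$ have empty intersection.

**Lemma 7.1.** *Let $K$ be a definable field of characteristic zero. Let $k\subseteq K$ be a subfield contained in no proper definable subfield. Let $H\le K^\times$ be definable, and suppose that for every finite $A\subseteq k$ there is $u\in K$ with $u+A\subseteq H$. Then $H=K^\times$.*

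*Proof.* Let $\varphi(x,y)$ be the formula $x+y\in H$. For a complete global $\varphi$-type $q$, put
$$X_q=\{a\in K:\varphi(x,a)\in q\}.$$
This set is definable by (S1).

The types $q$ with $k\subseteq X_q$ form a closed set. It is nonempty by hypothesis, and it is invariant under translation by $k$. By (S1), its points of maximal Cantor–Bendixson rank form a finite nonempty set, which $(k,+)$ permutes. A divisible group acts trivially on a finite set. So there is $q$ with $k\subseteq X_q$ and $X_q+c=X_q$ for all $c\in k$.

The group $G=\{c\in K:X_q+c=X_q\}$ is definable and contains $k$. By (S2), the same holds for $G_0=\bigcap_{c\in k^\times}cG$. The ring
$$F=\{c\in K:cG_0\subseteq G_0\}$$
is then definable and contains $k$. For nonzero $c\in F$, the chain of groups $c^nG_0$ stabilises, so $cG_0=G_0$. Thus $F$ is a field, and hence $F=K$.

Since $1\in G_0$, we get $G=K$ and therefore $X_q=K$. So any finitely many additive translates of $H$ have a common point. By (S3), $H=K^\times$. ∎

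*Proof of Theorem C.* Let $K_0$ be a definable field of characteristic zero with no proper definable subfield. Fix a prime $\ell$ and a primitive $\ell$-th root of unity $\zeta$. Put $K=K_0(\zeta)$ and $k=\mathbb Q(\zeta)$.

A definable subfield of $K$ meets $K_0$ in a definable subfield, so it contains $K_0$. Hence no proper definable subfield of $K$ contains $k$.

For $a,b\in K^\times$, let $(a,b)_K\in\operatorname{Br}(K)$ be the class of the symbol algebra of degree $\ell$. This pairing is bimultiplicative and antisymmetric. It vanishes exactly when $b$ is a norm from $K(a^{1/\ell})$ [GS, Chapter 4]. So the groups
$$a^\perp=\{b\in K^\times:(a,b)_K=0\}$$
form a family.

*Step 1.* Let $S$ be a finite nonempty set of places of $k$. Let $U_S\le k^\times$ consist of the elements that are $\ell$-th powers in $k_v$ for every $v\in S$. We claim that no proper definable subgroup of $K^\times$ contains $U_S$.

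Given a finite $A\subseteq k$, use weak approximation to choose $w\in k$ sufficiently large at every place in $S$. The $\ell$-th powers are open in $k_v^\times$, so
$$w^\ell+a=w^\ell(1+aw^{-\ell})\in U_S\qquad\text{for all } a\in A.$$
The claim now follows from Lemma 7.1. In particular, no proper definable subgroup of $K^\times$ contains $k^\times$.

*Step 2.* We show that $(a,b)_K=0$ for $a,b\in k^\times$.

We may assume that $\gamma=(a,b)_k$ is nonzero. By the Albert–Brauer–Hasse–Noether theorem, a Brauer class over a number field vanishes if it vanishes at every place. So the finite set $S$ of places where $\gamma$ does not split is nonempty. For $v\in S$, the element $a$ is not an $\ell$-th power in $k_v$.

By (S2), choose $u_1,\dots,u_m\in U_S$ with
$$u_1^\perp\cap\dots\cap u_m^\perp=\bigcap_{u\in U_S}u^\perp. \tag{5}$$
Let $M=k(u_1^{1/\ell},\dots,u_m^{1/\ell})$. Every $v\in S$ splits completely in $M$, so $M\otimes_k k_v\cong k_v^{[M:k]}$. By weak approximation, choose $\beta\in M^\times$ sufficiently close to $(a,1,\dots,1)$ in each of these products. Then $r=N_{M/k}(\beta)$ is not an $\ell$-th power in $k_v$ for any $v\in S$.

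The extension $k(r^{1/\ell})/k$ thus has local degree $\ell$ at every place in $S$. Restriction multiplies local invariants by the local degree. So this extension splits $\gamma$ at every place, and hence splits $\gamma$. A class split by $k(r^{1/\ell})$ is a symbol with first entry $r$, so
$$\gamma=(r,s)_k\qquad\text{for some } s\in k^\times.$$

On the other hand, $r$ is a norm from each $k(u_i^{1/\ell})$, so $r\in u_i^\perp$ for every $i$. By (5), $r^\perp\supseteq U_S$. Step 1 gives $r^\perp=K^\times$. Therefore $(a,b)_K=(r,s)_K=0$.

*Step 3.* Let $a\in k^\times$. Step 2 gives $a^\perp\supseteq k^\times$, so $a^\perp=K^\times$ by Step 1. Consequently $b^\perp\supseteq k^\times$ for every $b\in K^\times$, and Step 1 again gives $b^\perp=K^\times$.

So all symbols of degree $\ell$ over $K$ vanish. By the Merkurjev–Suslin theorem [GS, Chapter 8], these symbols generate $\operatorname{Br}(K)[\ell]$, which is therefore zero. Since $[K:K_0]$ is prime to $\ell$, restriction embeds $\operatorname{Br}(K_0)[\ell]$ in $\operatorname{Br}(K)[\ell]$. Brauer groups are torsion and $\ell$ was arbitrary, so $\operatorname{Br}(K_0)=0$.

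Finally, a stable division ring with centre $K_0$ is finite-dimensional over $K_0$ by Theorem A. It therefore equals $K_0$. ∎
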